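# On asymptotic stability in 3D of planar trapped equilibria for the screened Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** A plasma trapped in a one dimensional potential well is extended along two transversal directions. Under a Penrose condition, we prove that the resulting inhomogeneous equilibria of the screened Vlasov–Poisson system in $\mathbb R^3$ are nonlinearly Landau damped. The perturbations are compactly supported, small in a finite number of derivatives, and have no symmetry. The potential decays at the optimal rate $t^{-2}$ and the distribution scatters to the motion in the unperturbed well. The method adapts Cuccagna's treatment of planar $\phi^4$ kinks: vector fields act only on the transversal variables, and the longitudinal variable is handled by spectral theory and a modulation.

## §1 Introduction

Denote positions by $(x,y)\in\mathbb R\times\mathbb R^2$ and velocities by $p=(v,w)\in\mathbb R\times\mathbb R^2$. Put $\nabla=(\partial_x,\nabla_y)$ and $\rho[h]=\int h\,dp$, and let $W$ be the kernel of $(1-\Delta)^{-1}$ in $\mathbb R^3$. We study
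$$\partial_tf+p\cdot\nabla f-\nabla\Phi\cdot\nabla_pf=0,\qquad \Phi=U(x)+W*\rho[f],\tag{1.1}$$
where $U$ is the potential of a fixed planar background.

Let $V(x)$ be smooth with bounded derivatives. Set $z=(x,v)$, $e=v^2/2+V(x)$ and $\mathcal T=v\partial_x-V'\partial_v$. We assume:

**(H1)** $V(0)=0$ and $V''(0)>0$. There is a compact interval $I$, with $0$ in its interior, such that $xV'(x)>0$ on $I\setminus\{0\}$ and $V$ has the same value $e_1$ at both endpoints.

The well $\mathcal W=\{x\in I,\ e\le e_1\}$ is filled by periodic orbits of $\mathcal T$. Their frequency $\omega(e)$ is smooth and positive on $[0,e_1]$.

**(H2)** $\omega'\ne0$ on $[0,e_1]$.

An example is $V=1-\cos x$ with $e_1<2$. Take $0\le\mu\in C_c^\infty((-\infty,e_1)\times\mathbb R^2)$, and let $f_*=\mu(e,w)$ for $z\in\mathcal W$ and $f_*=0$ otherwise. Then $f_*$ is a stationary solution of (1.1), with $\Phi=V$, for $U=V-W*\rho[f_*]$.

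For $f=f_*+g$, $\rho=\rho[g]$ and $\phi=W*\rho$, the equation becomes
$$Lg=\nabla\phi\cdot\nabla_pf_*+\nabla\phi\cdot\nabla_pg,\qquad L=\partial_t+\mathcal T+w\cdot\nabla_y.\tag{1.2}$$
Let $\mathbf H$ be the space of elements of $H^{-1}(\mathbb R)$ supported in $I$. For $k\in\mathbb R^2$, $\varrho\in\mathbf H$ and $\varphi=(1+|k|^2-\partial_x^2)^{-1}\varrho$, the linear response of the density is
$$K(t,k)\varrho=\int e^{-itk\cdot w}e^{-t\mathcal T}\big(v\varphi'\mu_e+i\varphi\,k\cdot\nabla_w\mu\big)\,dp.\tag{1.3}$$
The Penrose condition is:

**(H3)** The operator $1-\int_0^\infty e^{-\lambda t}K(t,k)\,dt$ is invertible on $\mathbf H$, with inverse bounded uniformly for $\operatorname{Re}\lambda>0$ and $k\in\mathbb R^2$.

By Lemma 3.1, (H3) is an open condition on $\mu$ and holds for all small multiples of any given $\mu$. For convenience we prescribe the data at $t=1$.

**Theorem 1.1.** *Assume (H1)–(H3). Fix $\nu>0$ and a compact set $\mathcal C\subset\{z\in\operatorname{int}\mathcal W\}$ of phase space. There are $N$, $\epsilon_0$ and $C$ with the following property. If $g_1$ is smooth, supported in $\mathcal C$, and $\epsilon=\|g_1\|_{C^N}\le\epsilon_0$, then the solution of (1.1) with $f(1)=f_*+g_1$ exists for all $t\ge1$, and*
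$$|\phi|+t|\nabla_y\phi|\le C\epsilon t^{-2},\qquad|\partial_x\phi|+|\rho|\le C\epsilon t^{-2+\nu},$$
$$\Big(\frac1T\int_{T/2}^T\|\partial_t\nabla\phi\|_\infty^2\,dt\Big)^{1/2}\le C\epsilon T^{-3+\nu}\qquad(T\ge2).$$
*There is a continuous $g_\infty$ such that*
$$\|g(t)-e^{-t(\mathcal T+w\cdot\nabla_y)}g_\infty\|_\infty\le C\epsilon t^{-1+\nu}.$$
*If $\int g_1\ne0$, then $\liminf_{t\to\infty}t^2\|\phi(t)\|_\infty>0$.*

Nonlinear Landau damping near homogeneous equilibria on the torus is due to Mouhot and Villani [MV]; see also [BMM1]. For the screened system in the whole space it was proved in dimension at least 3 in [BMM2, HNR], and in dimension 2 in [HNX]. For the unscreened system see [IPWW].

The inhomogeneous problem was left open in [MV]. Near equilibria with trapped particles, the damping results we know are linear [BOY, D, FHR, HRSS], or nonlinear on a long but finite time interval and near vacuum [ChL]. The global result of [PW] concerns a repulsive point charge, where no orbit is trapped. We know of no earlier global nonlinear damping theorem for an inhomogeneous equilibrium with trapped particles. Here every particle is trapped in $x$, and the support may contain the elliptic point $z=0$. We do not treat unscreened interactions, equilibria that reach a separatrix, or the problem with no transversal variables.

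The strategy comes from Cuccagna [C]. He proves asymptotic stability of the $\phi^4$ kink after adding two transversal variables, whose dispersion replaces the decay that is missing on the line. He uses Klainerman's vector fields only in those variables, treats the longitudinal variable through the one dimensional linearized operator, and shifts that variable so that the slowly decaying mode enters only through its derivatives. In our setting the Galilean fields $t\nabla_y+\nabla_w$ replace the Lorentz fields and $\mathcal T$ replaces the Schrödinger operator. The shift is the function $\xi$ of §4.

We also borrow the Fourier norms of [BMM2], the smoothing estimates of Kato [Ka] and the normal forms of Shatah [Sh]. Integration by parts along perturbed characteristics is in the spirit of [HNR].

Two aspects of the problem determine the shape of the proof.

First, the force is of size $t^{-2}$, while velocity derivatives of $g$ grow like $t$. The nonlinearity is therefore of long range. The modulation replaces the force by its time derivative. This derivative decays faster because of phase mixing in the well, but we can prove this only in the mean over time.

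Second, the stationary points of the longitudinal motion make the density oscillate on the scale $1/t$ in $x$. We cannot bound high $x$ derivatives, so we propagate regularity in $t$ instead.

The plan is as follows. Sections 2 and 3 contain the linear theory, and §4 introduces the modulation and the vector fields. In §5 we set up a continuity argument, whose consequences for $g$ are drawn in §§6–7. The assumed inequalities are improved in §§8–10 and closed in §11. A lemma on characteristics is proved in §12. On a first reading one may take Lemmas 7.1, 7.2 and 10.1 for granted.

## §2 Action–angle decomposition and longitudinal mixing

By the isochoric Morse lemma [CV] and the usual construction of action–angle variables, there is a measure preserving diffeomorphism $z\mapsto Z=\sqrt{2J}e^{i\theta}$ of $\mathcal W$ onto a closed disc. In these variables $e$ is a smooth function of $J$, $de=\omega\,dJ$, and $\mathcal T=\omega\partial_\theta$. By (H2), $\omega$ can also be used to label the orbits. We expand $h=\sum_mh_m(e)e^{im\theta}$, so that $(e^{-t\mathcal T}h)_m=e^{-im\omega t}h_m$.

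For $e>V(x)$, let $\theta_\pm(x,e)$ be the angles of the points $(x,\pm\sqrt{2(e-V(x))})$. Put
$$s_m(x,e)=e^{-im\theta_+}-e^{-im\theta_-},$$
and $s_m=0$ for $e\le V(x)$. Then $s_0=0$, and $s_m$ is continuous in $e$ when $x\neq0$. We have $v\,d\theta=\omega\,dx$ along an orbit, and $v\,dv=de$ at fixed $x$. Hence
$$(vc(x))_m=\frac{\omega}{2\pi}\int c\,s_m\,dx,\qquad\int vh\,dv=\sum_m\int h_ms_{-m}\,de.\tag{2.1}$$

The smooth function $\operatorname{Im}(\bar Z\partial_vZ)$ is $O(v^2)$ on $x=0$. Thus $|\partial_v\theta|\lesssim(|x|+v^2)/(x^2+v^2)$, and integration gives
$$\|\partial_e\theta_\pm\|_{L^1(de)}\lesssim1,\qquad\|\partial_e\theta_\pm\|_{L^{6/5}(de)}\lesssim|x|^{-1/3}.\tag{2.2}$$

**Lemma 2.1.** *We have $\big\|\int e^{s\mathcal T}(vc(s,x))\,ds\big\|_{L^2(\mathcal W)}\lesssim\|c\|_{L^2(\mathbb R\times I)}$.*

*Proof.* Let $\tilde c$ be the Fourier transform of $c$ in $s$. By (2.1), the square of the left side is at most a constant times
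$$\sum_{m\ne0}\int\|\tilde c(-m\omega)\|_{L^2(I)}^2\,d\omega.$$
Substitute $\tau=-m\omega$. For each $\tau$, the sum of $|m|^{-1}$ over those $m$ for which $-\tau/m$ is in the range of $\omega$ is bounded. Plancherel's theorem concludes the proof. ∎

**Lemma 2.2.** *Let $b\in C^1[0,e_1]$ vanish near $e_1$. Then*
$$\int b(e)\,e^{-t\mathcal T}(vc)\,dv=\partial_x\int_I\kappa_b(t,x,x')c(x')\,dx',$$
*where*
$$\|\langle t\rangle\kappa_b\|_{L^\infty}+\|\langle t\rangle^{2/3}\kappa_b\|_{L^2(\mathbb R\times I\times I)}\lesssim\|b\|_{C^1}.$$

*Proof.* The integrand has mean zero on each orbit, so it equals $\mathcal Th$ for some $h$. Since $\int\mathcal Th\,dv=\partial_x\int vh\,dv$, formula (2.1) gives the representation with
$$\kappa_b=\sum_{m\ne0}\frac1{2\pi im}\int b\,e^{-im\omega t}s_m(x',e)s_{-m}(x,e)\,de.$$
Normalize $\|b\|_{C^1}=1$.

Summing the series, $\kappa_b$ is a combination of four integrals $\int bS(\Theta)\,de$ over $e>\max(V(x),V(x'))$. Here $S$ is the bounded sawtooth function of mean zero, and $\Theta=\vartheta-\omega t$ with $\vartheta=\theta_\pm(x,e)-\theta_\pm(x',e)$. If $S_1$ is a bounded primitive of $S$, then
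$$t\omega'S(\Theta)=S(\Theta)\partial_e\vartheta-\partial_eS_1(\Theta).$$
Integration by parts and (2.2) give the $L^\infty$ bound.

The $m$-th term of the series is $m^{-1}\hat u_m(mt)$, where $u_m$ is a bounded, compactly supported function of $\omega$. By (2.2),
$$\|u_m\|_{H^{2/3}}\lesssim\|u_m\|_{W^{1,6/5}}\lesssim|m|\big(|x|^{-1/3}+|x'|^{-1/3}\big).$$
The weighted $L^2$ norm of this term is therefore $O(|m|^{-7/6})$, which is summable. ∎

Define $\mathcal T^{-1}h=\sum_{m\ne0}(im\omega)^{-1}h_me^{im\theta}$. This operator is bounded on $L^\infty$.

**Lemma 2.3.** *Let $0\le a<1/2$, $\lambda\ge1$ and $\|h\|_\infty+\lambda^{-1}\|\nabla_zh\|_\infty\le A$. Then*
$$\Big\|(\lambda+|t|)^a\sup_x\Big|\int v\,e^{-t\mathcal T}\mathcal T^{-2}h\,dv\Big|\Big\|_{L^2_t}\lesssim A\lambda^{3/4}.$$

*Proof.* Regard $u_m=h_m/(\omega^2|\omega'|)$ and $s_{-m}(x,\cdot)$ as functions of $\omega$, extended by zero.

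We have $|u_m|\lesssim A$, and the total variation of $u_m$ is $O(A\lambda)$ because $|\partial_eh_m|\lesssim e^{-1/2}A\lambda$. Thus $\|u_m(\cdot+r)-u_m\|_2^2\lesssim A^2\min(1,\lambda|r|)$, which implies
$$\|u_m\|_{H^{a'}}\lesssim A\lambda^{a'}\qquad(0<a'<1/2).$$

By (2.2), the total variation of $s_{-m}$ is $O(|m|)$, uniformly in $x$. The $m$-th term in (2.1) is therefore bounded, for all $x$, by a constant times
$$|m|^{-1}\big(\langle\cdot\rangle^{-1}*|\hat u_m|\big)(mt).$$
A dyadic decomposition shows that convolution with $\langle\cdot\rangle^{-1}$ maps $L^2(\langle t\rangle^{2a'}dt)$ into $L^2(\langle t\rangle^{2a}dt)$ for $0\le a<a'<1/2$. So the $m$-th term has norm $O(|m|^{-3/2}A\lambda^{a'})$ with the weight $\langle t\rangle^a$. Use this once for the given $a$, and once for $a=0$, $a'=1/4$. ∎

## §3 The linearized equation

For a function $c(x,y)$, let $\hat c(x,k)$ be its Fourier transform in $y$. Let $L^{-1}h$ be the solution of $Lu=h$ with $u(1)=0$. The density of $L^{-1}(\nabla\phi\cdot\nabla_pf_*)$ has Fourier transform
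$$K*\hat\rho=\int_1^tK(t-s,k)\hat\rho(s,k)\,ds.$$

Define
$$\|\varrho\|_*=\inf\{\|a\|_\infty+\|b\|_2:\ \varrho=\partial_xa+b,\ \ a,b\text{ supported in }I\}.$$
Then $\|\varrho\|_{\mathbf H}\lesssim\min(\|\varrho\|_*,\|\varrho\|_1)$. The function $\varphi$ in (1.3) is the convolution of $\varrho$ with $e^{-\langle k\rangle|x|}/(2\langle k\rangle)$. Hence, uniformly in $k$,
$$\|(\varphi',\langle k\rangle\varphi)\|_2\lesssim\|\varrho\|_{\mathbf H},\quad\|(\varphi',\langle k\rangle\varphi)\|_\infty\lesssim\|\varrho\|_*,\quad\|\partial_x(\varphi',k\varphi)\|_1\lesssim\|\varrho\|_1.\tag{3.1}$$
We write HS for the Hilbert–Schmidt norm of operators on $\mathbf H$.

**Lemma 3.1.** *Split $K=K_1+K_2$ according to the two terms in (1.3). For every $j$, uniformly in $k$,*
$$\|\langle t\rangle^{2/3}\langle kt\rangle^jK_1\|_{L^2_t(\mathrm{HS})}\lesssim1,\qquad\|K_2\|_{\mathrm{HS}}\lesssim\min(|k|,1)\langle kt\rangle^{-j},$$
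$$\|K(t,k)\varrho\|_*\lesssim\langle t\rangle^{-1}\langle kt\rangle^{-j}\|\varrho\|_{\mathbf H}.\tag{3.2}$$
*In particular $\int_0^\infty\langle kt\rangle^j\|K\|\,dt\lesssim1$. The constants are bounded by a norm of $\mu$.*

*Proof.* Powers of $kt$ are absorbed by integration by parts in $w$. For $K_1$, apply Lemma 2.2 at fixed $w$, use (3.1), and integrate in $w$. For $K_2$, use that $e^{-t\mathcal T}$ is unitary, that $\|\varphi\|_2\lesssim\langle k\rangle^{-1}\|\varrho\|_{\mathbf H}$, and that the inclusion $L^2(I)\subset\mathbf H$ is Hilbert–Schmidt. ∎

**Lemma 3.2.** *Under (H3), the solution of $\varrho=S+K*\varrho$ is $\varrho=S+R*S$. For every $j$ and $T\ge1$, uniformly in $k$,*
$$\int_0^\infty\langle kt\rangle^j\|R(t,k)\|\,dt\lesssim1,\qquad\|\langle kt\rangle^jR\|_{L^2(T,\infty)}\lesssim T^{-1/2}.$$

*Proof.* Let $\tilde K$ be the Laplace transform of $K$, and $\tilde R=(1-\tilde K)^{-1}\tilde K$. By (H3) and the Paley–Wiener theorem, $\tilde R$ is the transform of some $R\in L^2(\mathbb R_+;\mathrm{HS})$. This is the resolvent kernel.

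Now restrict to $\lambda=i\tau$. By Lemma 3.1 and Plancherel's theorem, each function $M=(|k|\partial_\tau)^j\tilde K$ is bounded in operator norm and in $L^2_\tau(\mathrm{HS})$. It also satisfies
$$\|M(\cdot+r)-M\|_{L^2(\mathrm{HS})}\lesssim r^{2/3}+\min\big(|k|^{1/2},r|k|^{-1/2}\big),\qquad0<r\le1.\tag{3.3}$$
The resolvent identity and (H3) give (3.3) for $(1-\tilde K)^{-1}$. The Leibniz rule then gives (3.3), and the $L^2$ bound, for $(|k|\partial_\tau)^j\tilde R$.

For $t\ge T$, the mean of $|e^{irt}-1|^2$ over $0<r<1/T$ is bounded below. Therefore
$$\|\langle kt\rangle^jR\|_{L^2(T,\infty)}\lesssim T^{-2/3}+T^{-1/2}\min\big(|kT|^{1/2},|kT|^{-1/2}\big).$$
This proves the second assertion. The first follows from the Cauchy–Schwarz inequality and a sum over dyadic $T$. ∎

## §4 Modulation and transversal vector fields

Put
$$D=\partial_t+w\cdot\nabla_y,\qquad\Gamma=t\nabla_y+\nabla_w,\qquad Y=y-tw,\qquad F=(\phi,\nabla\phi).$$
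For $x\in I$ define the shift
$$\xi(t,x,y)=\frac{\phi(t,x,y)-\phi(t,0,y)}{V'(x)}=\frac x{V'(x)}\int_0^1\phi_x(t,rx,y)\,dr.$$
Then $V(x+\xi)$ agrees to first order with the perturbed potential, up to a term independent of $x$. The map $\phi_x\mapsto\xi$ is bounded on each $C^l(I)$ and commutes with $\partial_t$ and $\nabla_y$.

Since $[\mathcal T,\partial_x]=V''\partial_v$ and $(\xi V')_x=\phi_x$, we have
$$\phi_x\partial_vg=L(\xi\partial_xg)-\xi\partial_xLg-(D\xi)\partial_xg-\xi_x\mathcal Tg.\tag{4.1}$$
This identity is linear in $\phi$ and holds for arbitrary $g$. It turns (1.2) into
$$L(g-\xi\partial_xg)=\nabla\phi\cdot\nabla_pf_*+\mathcal N,\tag{4.2}$$
$$\mathcal N=\nabla_y\phi\cdot\nabla_wg-\xi\partial_xLg-(D\xi)\partial_xg-\xi_x\mathcal Tg.$$

In the coordinates $(t,z,Y,w)$, the fields $D,\nabla_y,\Gamma$ become $\partial_t,\nabla_Y,\nabla_w$, and $L$ becomes $\partial_t+\mathcal T$. For a function $h$ on phase space, let $\hat h(t,z,k,\eta)$ be its Fourier transform in $(Y,w)$. For such $h$, and for $c=c(t,x,y)$, set
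$$\|h\|_{j,q}=\sup_{k,\eta}\langle\eta\rangle^j\|\hat h\|_{L^q(\mathcal W)},\qquad\|c\|_{j,q}=\sup_k\langle kt\rangle^j\|\hat c\|_{L^q(I)}.$$

The first norm is conserved when $Lh=0$, and multiplication by a function in $C_c^\infty(\mathbb R^2_w)$ is bounded on it. We have $\|\rho[h]\|_{j,1}\le\|h\|_{j,1}$ and $t\nabla_y\rho[h]=\rho[\Gamma h]$. Products are given by
$$\widehat{ch}(k,\eta)=(2\pi)^{-2}\int\hat c(\ell)\,\hat h(k-\ell,\eta-t\ell)\,d\ell.\tag{4.3}$$
Consequently, for smooth compactly supported $b(z,w)$,
$$\|cb\|_{j,1}\lesssim\|c\|_{j,1},\qquad\|ch\|_{j,1}\lesssim t^{-2}\big(\|c\|_{j,1}\|h\|_{3,\infty}+\|c\|_{3,\infty}\|h\|_{j,1}\big).\tag{4.4}$$

**Lemma 4.1.** *If $b(e,w)$ is smooth and compactly supported, then*
$$\|L^{-1}(vcb)(t)\|_{j,2}\lesssim\sup_k\|\langle ks\rangle^j\hat c(s,x,k)\|_{L^2((1,t)\times I)}.$$

*Proof.* Apply $\Gamma$ at most $j$ times and take the Fourier transform in $Y$. The source becomes a sum of terms $v\,e^{isk\cdot w}(sk)^\alpha\hat c\,\nabla_w^\beta b$. Functions of $(e,w)$ commute with $e^{s\mathcal T}$. Apply Lemma 2.1 for each $w$, and integrate in $w$. ∎

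## §5 Short term behaviour and a continuity argument

Choose $\sigma>0$ small in terms of $\nu$, and let $\delta=\sigma/100$. Then choose $n$ large in terms of $\delta$, and $N$ large in terms of $n$ and $\sigma$. In exponents, $C$ always denotes an absolute constant.

For $\gamma=(\alpha,\beta)$, write $\partial^\gamma=\partial_{t,y}^\alpha\partial_{z,w}^\beta$. Put $q(0)=0$ and
$$q(\gamma)=\sigma|\alpha|+(1+\sigma+\delta)|\beta|-\sigma\qquad(\gamma\ne0).$$
For $T\ge2$, define the mean
$$[c]_T=\Big(\frac1T\int_{T/2}^T\|c(t)\|_\infty^2\,dt\Big)^{1/2}.$$

We use the classical local theory, for which see [R]. The kernels $W$ and $\nabla W$ are integrable against $e^{|y|/2}$, so the usual iteration applies in norms with this weight. It gives the following statement.

**Proposition 5.1.** *There is a unique smooth local solution. It continues as long as its velocity support is bounded, and all derivatives of $g$ and $F$ are $O(e^{-|y|/2})$, locally uniformly in time. For each $T_0$ and small $\epsilon$, the solution exists on $[1,T_0]$, and there*
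$$|\partial^\gamma g|+|\partial^\gamma F|\le C(T_0)\,\epsilon\, e^{-|y|/2},\qquad|\gamma|\le N.$$

Let $\epsilon_1=C_*\epsilon$ and $T_*\ge T_0\ge4$. Suppose that, for $1\le t\le T_*$ and $2\le T\le T_*$,
$$\langle y/t\rangle^2|F|\le\epsilon_1t^{-2+\delta},\tag{5.1}$$
$$\big[\langle y/t\rangle^2\partial^\gamma F\big]_T\le\epsilon_1T^{-3+\delta+q(\gamma)}\qquad(1\le|\gamma|\le N),\tag{5.2}$$
$$\|F\|_{n,2}\le\epsilon_1t,\qquad\|g\|_{n,1}\le\epsilon_1t^{8/5}.\tag{5.3}$$

**Proposition 5.2.** *One can choose $T_0$, then $C_*$, then $\epsilon_0$, so that (5.1)–(5.3) imply the same inequalities with $\epsilon_1/2$ in place of $\epsilon_1$.*

Until §11 we assume (5.1)–(5.3), with $\epsilon\le\epsilon_1$ and $\epsilon_1$ small. Implicit constants do not depend on $T_0$, $C_*$, $\epsilon$ or $T_*$.

We shall often use the Landau–Kolmogorov inequality
$$\|\partial^ju\|\lesssim\lambda^j\|u\|+\lambda^{j-M}\|\partial^Mu\|,\qquad\lambda\ge1,\quad0\le j\le M.\tag{5.4}$$
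Here $\partial^j$ stands for all derivatives of order $j$. The inequality holds in translation invariant norms, and in $L^2$ or $L^\infty$ norms of vector valued functions on intervals of length at least $1$.

## §6 Pointwise bounds on $g$

**Lemma 6.1.** *The $(z,w)$ supports of $f$ and $g$ stay in a fixed compact subset of $\operatorname{int}\mathcal W\times\mathbb R^2$. For $|\gamma|\le N$,*
$$|\partial^\gamma g|\lesssim\epsilon_1t^{\delta+q(\gamma)}\langle Y\rangle^{-2},\qquad\int|\partial^\gamma g|\,dp\lesssim\epsilon_1t^{-2+\delta+q(\gamma)}\log(2t).$$

*Proof.* Along a characteristic, the quantities $\mathfrak e=e+\phi$, $w$ and $Y$ satisfy
$$\mathfrak e'=D\phi,\qquad w'=-\nabla_y\phi,\qquad Y'=t\nabla_y\phi.\tag{6.1}$$
By (5.1) and (5.2), each of $e,w,Y$ changes by $O(\epsilon_1)$ in total. This proves the assertion on supports.

For bounded $w$ we have $\langle y/t\rangle^{-2}\lesssim t^2\langle Y\rangle^{-2}$. The derivative of $f-\mu(\mathfrak e,w)$ along a characteristic is $-\mu_eD\phi+\nabla_w\mu\cdot\nabla_y\phi$. Integrating it and using (5.1) and (5.2) gives the first bound for $\gamma=0$.

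For $\gamma\ne0$, use $\partial_Z^a\partial_{\bar Z}^b$ for the derivatives in $z$. We have
$$[\partial_Z^a\partial_{\bar Z}^b,\partial_\theta]=i(a-b)\partial_Z^a\partial_{\bar Z}^b.$$
When a derivative falls on $\omega$ in $\omega\partial_\theta g$, substitute
$$\partial_\theta g=\omega^{-1}(-Dg+\nabla\phi\cdot\nabla_pf).$$
It follows that $(L-\nabla\phi\cdot\nabla_p+i(a-b)\omega)\partial^\gamma g$ is a sum of terms of three kinds, with bounded coefficients:

1. $\partial^{\gamma'}g$, with $1\le|\gamma'|\le N$ and $q(\gamma')\le q(\gamma)-1-\delta$.
2. $\partial^{\gamma_1}F\,\partial^{\gamma_2}g$, with $1\le|\gamma_2|\le N$. Here either $\gamma_1=0$ and $q(\gamma_2)\le q(\gamma)$, or $\gamma_1\ne0$ and $q(\gamma_1)+q(\gamma_2)\le q(\gamma)+1+\delta$.
3. $\partial^{\gamma_1}F$. Here either $\gamma_1\ne0$ and $q(\gamma_1)\le q(\gamma)$, or $\gamma_1=0$ and $q(\gamma)\ge1+\delta$.

Let $E=\sum_{1\le|\gamma|\le N}t^{-q(\gamma)}|\partial^\gamma g|$. The weights are nonincreasing, and the imaginary term does not affect the modulus. Along characteristics we therefore get
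$$E'\le a_1(t)E+a_2(t)t^2\langle Y\rangle^{-2},$$
where
$$[a_1]_T\lesssim T^{-1-\delta}+\epsilon_1T^{-2+2\delta},\qquad[a_2]_T\lesssim\epsilon_1T^{-3+\delta}.$$
Gronwall's inequality gives the first bound. The second follows by integrating in $w$. ∎

Splitting the convolution at distance $r\in(0,1]$ gives
$$|(1,\nabla)\nabla W*M|(x,y)\lesssim\log(2/r)\sup_{x',y'}e^{-|y-y'|/2}|M(x',y')|+r\|\nabla M\|_\infty.\tag{6.2}$$

**Lemma 6.2.** *There are $C_1,c>0$ such that, for $|y|\ge C_1t$, the derivatives of $g$ of order at most $N-1$ and those of $F$ of order at most $N$ are $O(\epsilon_1e^{-c|y|})$.*

*Proof.* Let $m(t)=\sup e^{|y|/2}|g|$. Then $|F|\lesssim m(t)e^{-|y|/2}$. Velocities are bounded and $(L-\nabla\phi\cdot\nabla_p)g=\nabla\phi\cdot\nabla_pf_*$, so Gronwall's inequality gives $m(t)\lesssim\epsilon e^{C't}$ for some $C'$. Hence $|g|+|F|\lesssim\epsilon e^{-|y|/4}$ when $|y|/t$ is large.

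Interpolation with Lemma 6.1 on unit cubes gives the assertion for $g$. Using $\partial_t\rho=-\nabla\cdot\rho[pg]$, each derivative of $F$ of order between $1$ and $N$ is a sum of terms $(1,\nabla)\nabla W*M$. Here $M$ is a velocity moment of a derivative of $g$ of order at most $N-1$. Apply (6.2) with $r=e^{-|y|}$, and increase $C_1$. ∎

## §7 Various inequalities

**Lemma 7.1.** *For $|\alpha|+|\beta|\le20$,*
$$\|(D,\nabla_y)^\alpha(\partial_z,\Gamma)^\beta g\|_{n,1}\lesssim\epsilon_1t^{8/5+|\beta|+C\sigma}.$$

*Proof.* The norm $\|h\|_{n,1}$ is bounded by $\sum_{j\le n}\|\Gamma^jh\|_{L^1}$. For $|\alpha|+|\beta|=N-n-1$, Lemmas 6.1 and 6.2 therefore bound the left side by
$$\epsilon_1t^{2n+1}\,t^{\sigma|\alpha|+(1+\sigma+\delta)|\beta|}.$$
Work on $[T/2,T]$ in the coordinates $(t,z,Y,w)$. Rescale $(t,Y)$ by $T^\sigma$ and $(z,w)$ by $T^{1+\sigma+\delta}$. Apply (5.4) with $\lambda=T^\sigma$, using (5.3) at order zero. The term of highest order is negligible when $N$ is large. ∎

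We now introduce notation for bounds with small losses.

* For $c(t,x,y)$, $x\in I$, we write $c\in\mathcal F(a)$ if
$$|(t\nabla_y)^j\partial_{t,y}^\alpha\partial_x^lc|\lesssim\epsilon_1t^{a+l}t^{C\sigma}.$$
* For $h$ with bounded $(z,w)$ support, we write $h\in\mathcal G(a)$ if
$$|\Gamma^j\partial_{t,y}^\alpha\partial_z^\beta h|\lesssim\epsilon_1t^{a+|\beta|}t^{C\sigma}\langle Y\rangle^{-2}.$$
* The classes $\bar{\mathcal F}(a)$ and $\bar{\mathcal G}(a)$ are defined in the same way, with $t^{C\sigma}$ replaced by a function $b(t)$ such that $[b]_T\lesssim T^{C\sigma}$.

In each case the same derivatives must be $O(\epsilon_1e^{-c|y|})$ for $|y|\ge C_1t$. We start with derivatives of order up to 12. Each later differentiation uses one of them, and we never need more.

The following rules are immediate:
$$\mathcal F(a)\mathcal G(b)\subset\mathcal G(a+b),\qquad\mathcal F(a)\,C_c^\infty(z,w)\subset\mathcal G(a+2),$$
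$$\|h\|_{4,\infty}\lesssim\epsilon_1t^{a+C\sigma}\ \ (h\in\mathcal G(a)),\qquad\|c\|_{4,\infty}\lesssim\epsilon_1t^{a+2+C\sigma}\ \ (c\in\mathcal F(a)).$$
They remain true, in the mean, if one factor is barred. Sobolev's inequality in time gives $\bar{\mathcal F}(a)\subset\mathcal F(a+\frac12)$, and likewise for $\mathcal G$.

**Lemma 7.2.** *We have*
$$g\in\mathcal G(0),\qquad F,\xi,\rho\in\mathcal F(-2),\qquad\mathcal N\in\bar{\mathcal G}(-2),$$
$$\partial_{t,y}F,\ \partial_{t,y}\xi\in\bar{\mathcal F}(-3),\qquad\partial_xF,\ \xi_x\in\bar{\mathcal F}(-2).$$
*More precisely, for one additional transversal derivative,*
$$[\nabla_y\partial_{t,y}F]_T\lesssim\epsilon_1T^{-4+2\delta}.\tag{7.1}$$

*Proof.* Without the fields $\Gamma$ and $t\nabla_y$, the bounds on $g$ and $F$ follow from Lemmas 6.1 and 6.2, from (5.1) and (5.2), and from Sobolev's inequality in time.

Let $h=\partial_{t,y}^\alpha\partial_z^\beta g$ have order at most 13. Lemma 7.1, Fourier inversion and the embedding $W^{2,1}(\mathbb R^2_z)\subset L^\infty$ give
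$$|\Gamma^{n-3}h|\lesssim\epsilon_1t^{20}.$$
Since $t\nabla_y\rho[h]=\rho[\Gamma h]$, the same bound holds for $(t\nabla_y)^{n-3}$ applied to the corresponding derivatives of $F$.

Apply (5.4) with $\lambda=t^\delta$. For $g$ use the variable $w$ at fixed $(t,z,Y)$ with $|Y|\lesssim t$, and for $F$ use the variable $y/t$. Since $n\delta$ is large, each field $\Gamma$ or $t\nabla_y$ costs at most $t^\delta$. This proves (7.1) and the assertions on $g$ and $F$. Those on $\xi$ and $\rho$ follow.

Now $\nabla_pg$ and $\partial_xg$ belong to $\mathcal G(1)$. By (1.2),
$$Lg\in\mathcal G(0),\qquad\mathcal Tg=Lg-Dg\in\mathcal G(0),\qquad\partial_xLg\in\bar{\mathcal G}(0).$$
For the last inclusion we used $\partial_xF\in\bar{\mathcal F}(-2)$. Each of the four terms of $\mathcal N$ therefore belongs to $\bar{\mathcal G}(-2)$. ∎

The next estimate has no loss, and this will be essential in §9.

**Lemma 7.3.** *We have $\|\nabla_pg\|_{3,2}\lesssim\epsilon_1t$.*

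*Proof.* Put $u=g-\xi\partial_xg-\phi\mu_e$. The $p$ derivatives of the last two terms are in $\mathcal G(0)$, so it suffices to estimate $u$. By (4.2),
$$Lu=\Lambda+\mathcal N,\qquad\Lambda=-\mu_eD\phi+\nabla_y\phi\cdot\nabla_w\mu.\tag{7.2}$$
Since both $\phi$ and $\phi_x$ are components of $F$, Lemma 7.2 gives $\nabla_z\Lambda\in\bar{\mathcal G}(-1)$ and $\nabla_y\Lambda\in\bar{\mathcal G}(-2)$.

Differentiating (7.2) in $y$ and integrating in time gives $\|\nabla_yu\|_{3,2}\lesssim\epsilon_1$. Also $\Gamma u\in\mathcal G(0)$. This bounds $\nabla_wu=\Gamma u-t\nabla_yu$.

Next we claim that $\|\mathcal Tu\|_{3,2}\lesssim\epsilon_1$. The function $\mathcal T\Lambda$ is a sum of terms $vcb(e,w)$ with $c\in\bar{\mathcal F}(-3)$. By Lemma 4.1 their contribution is bounded by
$$\epsilon_1\Big(\int_1^\infty s^{-2+C\sigma}\,ds\Big)^{1/2}\lesssim\epsilon_1.$$
For the other source we use $\mathcal T=L-D$. Up to a free solution of size $O(\epsilon_1)$,
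$$\mathcal TL^{-1}\mathcal N=\mathcal N-L^{-1}D\mathcal N,$$
and the right side is $O(\epsilon_1)$ by Lemma 7.2. This proves the claim.

Finally,
$$(L+i\omega)\partial_Zu=\partial_Z(\Lambda+\mathcal N)-\omega^{-1}(\partial_Z\omega)\mathcal Tu.$$
The first term on the right is in $\bar{\mathcal G}(-1)$, and the second has norm $O(\epsilon_1)$. Integration in time gives $\|\nabla_zu\|_{3,2}\lesssim\epsilon_1t$. ∎

## §8 Low order estimates for the field

**Lemma 8.1.** *We have $\|\hat\rho(t,k)\|_{\mathbf H}\lesssim\epsilon_1\langle kt\rangle^{-4}$, and*
$$|F|+t|\nabla_yF|\lesssim\epsilon_1t^{-2}\log(2t),\qquad[\partial_tF]_T\lesssim\epsilon_1T^{-3+\delta/2}.$$

*Proof.* By Proposition 5.1 we may take $t\ge2$ and $T\ge4$. Let $\chi(t)$ be smooth, equal to $0$ near $t=1$ and to $1$ for $t\ge2$. Put
$$\mathcal N_1=\chi\mathcal N+\chi'(g-\xi\partial_xg)\in\bar{\mathcal G}(-2),\qquad u_1=L^{-1}\mathcal N_1.$$
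By (4.2),
$$\chi\hat\rho=\hat S+K*(\chi\hat\rho),\qquad S=\chi\big(\partial_x(\xi\rho)-\xi_x\rho\big)+\rho[u_1].\tag{8.1}$$
We claim that
$$\|\hat S\|_*\lesssim\epsilon_1\langle kt\rangle^{-4},\qquad\big\|\,\|\partial_t\hat S\|_*\big\|_{L^2(T/2,T)}\lesssim\epsilon_1T^{-1/2+\delta/4}\langle kT\rangle^{-3}.\tag{8.2}$$

The first part of $S$ satisfies (8.2), because $\xi\rho$ and $\xi_x\rho$ belong to $\mathcal F(-7/2)$.

For the second part, fix $k$. Let $u^\sharp$ and $\mathcal N^\sharp$ be the Fourier transforms of $u_1$ and $\mathcal N_1$ in $Y$ alone. Then $(\partial_t+\mathcal T)u^\sharp=\mathcal N^\sharp$. Since $\mathcal N_1\in\bar{\mathcal G}(-2)$, the derivatives of $u^\sharp$ in $w$ of order at most 4 are $O(\epsilon_1)$.

A moment $\rho[au_1]$, with $a$ a polynomial in $p$, has Fourier transform $\int ae^{-itk\cdot w}u^\sharp\,dp$. Integration by parts in $w$ bounds it by $\epsilon_1\langle kt\rangle^{-4}$. This proves the first half of (8.2).

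For the second half we use
$$\partial_t\rho[u_1]=\rho[\mathcal N_1]-\nabla_y\cdot\rho[wu_1]-\partial_x\rho[vu_1].$$
The first two terms are acceptable by the bounds just obtained, since $|k|\langle kt\rangle^{-4}\le t^{-1}\langle kt\rangle^{-3}$.

The orbit average of $u^\sharp$ does not contribute to the last term. The rest of $u^\sharp$ equals
$$\mathcal T^{-1}\mathcal N^\sharp-\mathcal T^{-2}\partial_t\mathcal N^\sharp+\int_1^te^{-(t-s)\mathcal T}\mathcal T^{-2}\partial_s^2\mathcal N^\sharp(s)\,ds.$$
The first two terms here have means $O(\epsilon_1T^{-2+C\sigma})$. To the integrand we apply Lemma 2.3 with $\lambda=s$ and $a=\frac12-\frac\delta4$. The corresponding constant $A(s)$ has means $O(\epsilon_1T^{-2+C\sigma})$, so
$$\int_1^{T_*}A(s)s^{3/4}\,ds\lesssim\epsilon_1.$$
The same estimates hold after three derivatives in $w$. These provide the factor $\langle kT\rangle^{-3}$, and (8.2) follows.

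By Lemma 3.2 and the inequality $\langle kt\rangle\lesssim\langle k(t-s)\rangle\langle ks\rangle$, we get $\|\hat\rho\|_{\mathbf H}\lesssim\epsilon_1\langle kt\rangle^{-4}$. Inserting this in (8.1) and using (3.2),
$$\|\hat\rho\|_*\lesssim\epsilon_1\log(2t)\langle kt\rangle^{-4}.$$

Equation (8.1) may be differentiated in $t$, because all its terms vanish near $t=1$. We then use the following fact. Suppose that, for a fixed $b>0$ and all $T\ge2$,
$$\|r\|_{L^1(0,T)}\lesssim\log T,\qquad\|r\|_{L^2(T/4,\infty)}\lesssim T^{-1/2},\qquad\|h\|_{L^2(T/2,T)}\lesssim T^{-1/2+b}.$$
Then $\|r*h\|_{L^2(T/2,T)}\lesssim T^{-1/2+b}\log T$. To see this, split $h$ at time $T/4$ and apply Young's inequality.

Use this fact first with the kernel $R$ in $\mathbf H$, and then with (3.2). We obtain
$$\big\|\,\|\partial_t\hat\rho\|_*\big\|_{L^2(T/2,T)}\lesssim\epsilon_1T^{-1/2+\delta/2}\langle kT\rangle^{-3}.$$
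The lemma now follows from (3.1) and integration in $k$. ∎

## §9 High order estimates for the transversal vector fields

**Lemma 9.1.** *We have $\|F\|_{n,2}\lesssim(\epsilon+\epsilon_1^2)t$ and $\|g\|_{n,1}\lesssim\epsilon_1t^{3/2}$.*

*Proof.* Write
$$g=g^{\rm free}+L^{-1}(\nabla\phi\cdot\nabla_pf_*)+Q,\qquad Q=L^{-1}(\nabla\phi\cdot\nabla_pg).$$
Here $g^{\rm free}$ is the free solution with data $g_1$, and $\|g^{\rm free}\|_{n,1}\lesssim\epsilon$. We shall prove
$$\|Q\|_{n,1}\lesssim\epsilon_1^2t.\tag{9.1}$$

Granting this, Lemma 3.2 and (3.1) give the bound on $F$. By Lemma 4.1 and (5.3), the term $L^{-1}(v\phi_x\mu_e)$ has norm $O(\epsilon_1t^{3/2})$. The term $L^{-1}(\nabla_y\phi\cdot\nabla_w\mu)$ has norm $O(\epsilon_1t)$, because $\int|k|\langle\eta-ks\rangle^{-2}ds\lesssim1$. This gives the bound on $g$.

To prove (9.1), fix $(k,\eta)$. By (4.3), $\hat Q(t,k,\eta)$ is an integral over $s\in[1,t]$ and $\ell\in\mathbb R^2$. We divide it into two regions.

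*The region $s|\ell|\ge|\eta|/2$.* Put the weight $\langle\eta\rangle^n$ on the field. By (5.3), Lemma 7.3 and the Cauchy–Schwarz inequality in $z$, the contribution is at most a constant times
$$\int_1^t\!\!\int\|F(s)\|_{n,2}\|\nabla_pg(s)\|_{3,2}\langle\eta-s\ell\rangle^{-3}\,d\ell\,ds\lesssim\epsilon_1^2t.$$

*The region $s|\ell|<|\eta|/2$.* Here $\langle\eta\rangle\lesssim\langle\eta-s\ell\rangle$, so we put the weight on $g$. By Lemma 7.1, (1.2), (4.4) and the last inequality in (3.1),
$$s^{-1}\|(\partial_x,\nabla_w)g\|_{n,1}+\|\mathcal Tg\|_{n,1}+\|\partial_xLg\|_{n,1}\lesssim\epsilon_1s^{8/5+C\sigma}.\tag{9.2}$$
For $c\in\mathcal F(a)$ we have $\int\|\hat c(s,\ell)\|_\infty\,d\ell\lesssim\epsilon_1s^{a+C\sigma}$. The same holds in the mean for $c\in\bar{\mathcal F}(a)$.

For each $\ell$, the time runs over $[1,s_\ell]$, where $s_\ell=\min(t,|\eta|/(2|\ell|))$. Apply (4.1) to the single Fourier mode $\hat\phi(s,x,\ell)e^{i\ell\cdot y}$, and integrate the term $L(\xi\partial_xg)$ exactly. The remaining terms, together with $\nabla_y\phi\cdot\nabla_wg$, are the four terms of $\mathcal N$. By Lemma 7.2 and (9.2), their contribution is at most
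$$\epsilon_1^2\int_1^ts^{-2/5+C\sigma}\,ds\lesssim\epsilon_1^2t.$$

A boundary term at time $s$ is bounded by $\epsilon_1^2s^{13/5+C\sigma}\langle s\ell\rangle^{-3}$. For $s=1$ and for $s=t$, its integral in $\ell$ is $O(\epsilon_1^2t^{3/5+C\sigma})$. For $s=s_\ell<t$, use $s$ as the radial variable. Then $d\ell$ is a constant multiple of $|\eta|^2s^{-3}ds$, and $\langle s\ell\rangle\approx\langle\eta\rangle$. The integral is again $O(\epsilon_1^2t^{3/5+C\sigma})$. This proves (9.1). ∎

## §10 High order estimates in $t$ and $y$

Let $\Psi=\Psi_{s,t}$ be the backward characteristic flow from time $t$ to time $s$, and let $\tau=t-s$. The following lemma is proved in §12.

**Lemma 10.1.** *Let $h$ be a $C^1$ function supported in $\operatorname{supp}f_*$. Then*
$$\partial_v(h\circ\Psi)=-\tau\frac{\omega'}{\omega}(e)\,v\,(\mathcal Th)\circ\Psi+O(1+\tau s^{-1+2\delta})\|\nabla_{z,y,w}h\|_\infty,$$
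$$\nabla_w(h\circ\Psi)=-\tau(\nabla_yh)\circ\Psi+O(1+\tau s^{-1+2\delta})\big(\|\nabla_{y,w}h\|_\infty+s^{-1}\|\nabla_zh\|_\infty\big).$$

For $\tau\ge1$, divide these identities by $\tau$ and integrate by parts in $p$, using (H2). For $\tau\le1$, estimate directly. With $r(t,s)=\langle t-s\rangle^{-1}+s^{-1+2\delta}$ and any polynomial $a(p)$, we obtain
$$\Big|\int v\,(\mathcal Th)\circ\Psi\,dp\Big|\lesssim r(t,s)\|h\|_{C^1},\tag{10.1}$$
$$\Big|\int a\,(\nabla_yh)\circ\Psi\,dp\Big|\lesssim r(t,s)\big(\|(1,\nabla_{y,w})h\|_\infty+s^{-1}\|\nabla_zh\|_\infty\big).\tag{10.2}$$

In the rest of this section $\partial^\alpha=\partial_{t,y}^\alpha$ and $A(t)=\epsilon_1t^{-3+\sigma(N-2)}$. We may assume $\sigma(N-2)\ge4$.

**Lemma 10.2.** *Let $|\alpha|=N-1$, and let $a(p)$ be a polynomial. Suppose that $a=v$, or that $\partial^\alpha$ contains a $y$ derivative. Then*
$$\big[\rho[a\,\partial^\alpha g]\big]_T\lesssim A(T)T^{5\delta}.$$

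*Proof.* With $\psi=\partial^\alpha\phi$,
$$(L-\nabla\phi\cdot\nabla_p)\partial^\alpha g=\nabla\psi\cdot\nabla_pf_*+\sum_{\substack{\alpha_1+\alpha_2=\alpha\\\alpha_1\ne0}}\binom{\alpha}{\alpha_1}\nabla\partial^{\alpha_1}\phi\cdot\nabla_p\partial^{\alpha_2}g.$$
We integrate along characteristics.

By (5.2) and Lemma 6.1, the sum is bounded in the mean by $A(s)s^{1+3\delta}\langle Y\rangle^{-2}$. The variable $Y$ changes by $O(1)$, and $\int\langle Y\rangle^{-2}dp\lesssim t^{-2}\log(2t)$ on the support. So the sum contributes $O(A(t)t^{4\delta})$. The data contribute $O(\epsilon t^{-2}\log(2t))$, which is smaller.

It remains to treat the first term. If $a=v$, write it as
$$\mathcal T(\psi\mu_e)+\nabla_y\cdot(\psi\nabla_w\mu),$$
and apply (10.1) and (10.2). If $\partial^\alpha=\partial_{y_i}\partial^{\alpha'}$, write it as $\partial_{y_i}h$ with $h=\nabla\partial^{\alpha'}\phi\cdot\nabla_pf_*$, and apply (10.2).

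In either case (5.2) shows that the contribution is bounded by
$$\int_1^tr(t,s)B(s)\,ds,\qquad[B]_T\lesssim A(T)T^{2\delta}.$$
Young's inequality concludes the proof. ∎

**Lemma 10.3.** *For $|\alpha|=N$ we have $[\partial^\alpha F]_T\lesssim A(T)T^{6\delta}$.*

*Proof.* We show that $\partial^\alpha\rho$ is a sum of first spatial derivatives of functions $M$ satisfying $[M]_T\lesssim A(T)T^{5\delta}$.

Suppose $\partial^\alpha$ contains a $y$ derivative. Factor out one other derivative, and use $\partial_t\rho=-\nabla\cdot\rho[pg]$ if it is $\partial_t$. The resulting moments are covered by Lemma 10.2.

Suppose $\partial^\alpha=\partial_t^N$. The continuity and momentum equations give
$$\partial_t^N\rho=-\partial_x\rho[v\,\partial_t^{N-1}g]+\nabla\cdot\rho[p\,w\cdot\nabla_y\partial_t^{N-2}g]+\nabla_y\cdot\partial_t^{N-2}\big(\rho[f]\nabla_y\phi\big).$$
Lemma 10.2 applies to the first two terms. The last is bounded by the Leibniz rule, (5.2) and Lemma 6.1.

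In all cases (5.2) and Lemma 6.1 give $[\nabla M]_T\lesssim A(T)T^6$. Apply (6.2) with $r=T^{-7}$. ∎

## §11 Closure of the inequalities

*Proof of Proposition 5.2.* We show that (5.1), (5.2) and the second inequality in (5.3) hold with an additional factor $O(t^{-\delta/4})$ or $O(T^{-\delta/4})$. By Lemma 6.2, the weight $\langle y/t\rangle^2$ may be ignored.

For (5.1) this follows from Lemma 8.1. For the second inequality in (5.3) it follows from Lemma 9.1.

Consider (5.2) with no $x$ derivative. By Lemmas 8.1 and 10.3,
$$[\partial_{t,y}^\alpha F]_T\lesssim\epsilon_1T^{-3+\delta/2+\sigma(|\alpha|-1)}$$
for $|\alpha|=1$ and for $|\alpha|=N$; in the second case we used $\sigma=100\delta$. Inequality (5.4) with $\lambda=T^\sigma$ extends this to all intermediate orders.

Now let $\partial^\gamma=\partial_x\partial^{\gamma'}$. We have
$$\partial_xF=\big(\phi_x,\ \phi-\Delta_y\phi-\rho,\ \nabla_y\phi_x\big).$$
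Apart from $\rho$, each term is a component of $F$ or of $\nabla_yF$. For these terms, (5.1) and (5.2) give the required bound with a gain of at least $T^{-\delta}$. For $\rho$, Lemma 6.1 gives the bound
$$\epsilon_1t^{-2+\delta+q(\gamma')}\log(2t).$$
Since $q(\gamma)\ge q(\gamma')+1+\delta$, this has a gain of $t^{-\delta}\log(2t)$.

Choose $T_0$ so large that these gains improve the constants by a factor $1/2$ after time $T_0$. Next choose $C_*$ so large that Proposition 5.1 gives the improved inequalities up to time $T_0$. Finally, by Lemma 9.1, the first inequality in (5.3) is improved if $C_*$ is large and $\epsilon_0$ is small. ∎

*Proof of Theorem 1.1.* By Propositions 5.1 and 5.2 and Lemma 6.1, the solution is global and (5.1)–(5.3) hold for all times. We have $\|\hat\phi\|_{L^\infty_x}\lesssim\|\hat\rho\|_{\mathbf H}$. So the first estimate in Lemma 8.1, integrated in $k$, gives
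$$|\phi|+t|\nabla_y\phi|\lesssim\epsilon t^{-2}.$$
The other bounds on the field and the density are contained in Lemmas 8.1 and 6.1.

In (7.2), the supremum of $|\Lambda+\mathcal N|$ has integral $O(\epsilon t^{-1+C\sigma})$ over $[t,\infty)$. Also $|g-u|\lesssim\epsilon t^{-1+C\sigma}$. Hence $e^{t(\mathcal T+w\cdot\nabla_y)}g(t)$ converges uniformly at the stated rate, provided $C\sigma\le\nu$.

For the last assertion, conservation of mass gives $\int\phi\,dx\,dy=\int g_1$. By the maximum principle, $|\phi|\le\|\phi\|_\infty e^{-\operatorname{dist}(x,I)}$. Together with Lemma 6.2 this yields, for some $c'>0$,
$$\Big|\int g_1\Big|\lesssim t^2\|\phi(t)\|_\infty+\epsilon e^{-c't}.\qquad∎$$

## §12 Proof of Lemma 10.1

By (5.1), (5.2) and (7.1), the following bounds hold in the mean:
$$|\phi_x|+|\phi_{xx}|\lesssim\epsilon_1r^{-2+2\delta},\qquad|\partial_{t,y}F|\lesssim\epsilon_1r^{-3+2\delta},\qquad|\nabla_y\partial_{t,y}F|\lesssim\epsilon_1r^{-4+2\delta}.$$
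Here $r\in[s,t]$ denotes time.

Differentiate a characteristic with respect to its velocity at time $t$. Call $\dot Z,\dot y,\dot w,\dot{\mathfrak e}$ the resulting variations, so that $\dot y(t)=0$. Let $\Theta,\Upsilon,\Omega$ be the suprema of $|\dot Z|,|\dot y|,|\dot w|$ on $[s,t]$. Linearizing (6.1) and integrating from $t$ gives
$$|\dot w(r)-\dot w(t)|\lesssim\epsilon_1r^{2\delta}\big(r^{-2}\Theta+r^{-3}\Upsilon\big),\tag{12.1}$$
$$|\dot{\mathfrak e}(r)-\dot{\mathfrak e}(t)|\lesssim\epsilon_1r^{2\delta}\big(r^{-2}\Theta+r^{-3}\Upsilon+r^{-2}\Omega\big).\tag{12.2}$$
A second integration of (12.1) gives
$$|\dot y(r)+(t-r)\dot w(t)|\lesssim\epsilon_1s^{2\delta}\big(s^{-1}\Theta+s^{-2}\Upsilon\big).\tag{12.3}$$

The longitudinal equation is $Z'=i\omega Z-\phi_x\partial_vZ$. The variation of $e$ is $\dot{\mathfrak e}-\phi_x\dot x-\nabla_y\phi\cdot\dot y$. Therefore
$$\dot Z'=i\omega\dot Z+iZ\omega'(e)\dot{\mathfrak e}+O\big((|\phi_x|+|\phi_{xx}|)\Theta+|\nabla_yF|\Upsilon\big).$$
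By (6.1), $e(r)-e(t)=O(\epsilon_1r^{-2+2\delta})$. Put
$$\zeta(r)=\dot Z(r)+(t-r)\,\omega'(e(t))\,\dot{\mathfrak e}(t)\,iZ(r).$$
In the equation for $\zeta$, the term $iZ\omega'(e(t))\dot{\mathfrak e}(t)$ cancels. The term $i\omega\zeta$ does not affect the modulus. Using (12.2), we get
$$|\zeta(r)|-|\dot Z(t)|\lesssim\epsilon_1s^{2\delta}\Big(s^{-1}\Theta+s^{-2}\Upsilon+s^{-1}\tau|\dot{\mathfrak e}(t)|+\min(\tau s^{-2},s^{-1})\,\Omega\Big).\tag{12.4}$$

For the derivative in $v$, we have $\dot{\mathfrak e}(t)=v$, $\dot w(t)=0$ and $\dot Z(t)=O(1)$. Since $\epsilon_1$ is small, (12.1), (12.3) and (12.4) give $\Theta\lesssim1+\tau$, and then
$$|\zeta|+\Upsilon+\Omega\lesssim1+\tau s^{-1+2\delta}.$$
The vector $iZ(s)$ represents $\partial_\theta=\omega(e(s))^{-1}\mathcal T$, and $\omega(e(s))=\omega(e(t))+O(s^{-2+2\delta})$. The chain rule gives the first formula of the lemma.

For a derivative in $w$, we have $\dot Z(t)=\dot{\mathfrak e}(t)=0$ and $|\dot w(t)|=1$. The same three inequalities give
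$$\Upsilon\lesssim\tau,\qquad\Theta\lesssim\tau s^{-2+2\delta},\qquad\Omega\lesssim1+\tau s^{-3+2\delta},$$
and $\dot y(s)=-\tau\dot w(t)+O(\tau s^{-2+2\delta})$. The chain rule gives the second formula. ∎
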